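\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\thesection.\Alph{subsection}}

\title{The fastest chaotic mixing allowed by a no-slip wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This work determines how fast a smooth flow can homogenize a diffusing scalar in a container with a no-slip wall. No stirring protocol with bounded second derivatives can halve every concentration fluctuation in less than a constant times $\kappa^{-1/3}$, where $\kappa$ is the diffusivity. In every smooth, simply connected planar container we construct one smooth, deterministic, time-periodic flow, independent of $\kappa$, that attains this time. For that flow we also prove that the variance of a blob of dye follows the law $t^{-1}$, up to an arbitrarily small power of $\kappa^{1/3}t$, until exponential decay takes over.
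\end{abstract}

\tableofcontents

\section{Introduction}

\begin{quote}
O wicked wall, through whom I see no bliss!\\
Shakespeare, \emph{A Midsummer Night's Dream}, act V scene 1
\end{quote}

When a viscous liquid is stirred in a jar, the last of it to be mixed lies against the glass. Fluid next to a no-slip wall hardly moves, and it goes on releasing unmixed material long after the middle has become nearly uniform. Anyone who designs a mixer would like to know how much of this delay is unavoidable.

Our starting point is Section III of the review by \citet{Aref2017}, which follows \citet{Gouillart2007,Gouillart2008}. There the middle of the container is modeled as an ideal mixer, fed with strips of unmixed fluid from the wall. The model predicts that the variance in a central region falls as $t^{-2}$, up to a logarithm, for times $t\ll\kappa^{-1/4}$. The prediction agrees with experiment, but the ideal behavior of the middle is an assumption. In its Section IX.D the review leaves open how the dynamics of a flow with walls governs a scalar of finite diffusivity. The sticking of trajectories to a wall was studied earlier by \citet{Jones1994}. For rapidly fluctuating random flows, boundary-layer arguments give a final decay rate of order $\kappa^{1/2}$ \citep{Chertkov2003,Lebedev2004}; see \citet{Zaggout2012} for computations with other protocols.

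The rigorous theory has advanced furthest where there is no wall. A logarithmic dissipation time is known for random flows \citep{Bedrossian2021,Melzi2026}, for contact Anosov flows \citep{Tao2023}, and for a time-periodic Lipschitz flow on the torus \citep{Elgindi2025}. \citet{Jiang2026} have built a smooth steady exponential mixer on the three-torus. With walls, or with the neutral points that model them, the available results mainly concern stirring without diffusion. They include the steady flow of \citet{MacKay2008}, polynomial decay of correlations for linked twist maps \citep{Springham2014} and for maps of Katok type \citep{Pesin2020}, and mixing without a rate in general containers \citep{Hu2026}. General theorems turn mixing into enhanced dissipation \citep{Constantin2008,Kiselev2008,Feng2019,CotiZelati2020}, but their rates need not be sharp. We know of no earlier smooth no-slip flow, chosen independently of $\kappa$, that has been proved to have the optimal dissipation time.

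Here we find that time and construct such a flow. Section~\ref{sec:limit} gives the limit that every protocol must obey, and Section~\ref{sec:flow} builds the flow. We then follow the scalar near the wall, in Section~\ref{sec:wall}, and in the bulk, in Section~\ref{sec:bulk}. The two descriptions are joined in Section~\ref{sec:rates}. Section~\ref{sec:persp} discusses what remains open.

\subsection{Mixing in a closed container}

Let $\Omega$ be a bounded connected domain with smooth boundary. The concentration $\theta$ obeys
\begin{equation}\label{eq:ade}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,\qquad
\nabla\cdot u=0,\qquad
u=0\ \text{ and }\ \partial_\nu\theta=0\ \text{ on }\partial\Omega .
\end{equation}
We subtract its conserved mean, so that $\int_\Omega\theta=0$ throughout. The norm and inner product of $L^2(\Omega)$ are written $\|\cdot\|$ and $\ip{\cdot}{\cdot}$, and $\|\theta(t)\|^2$ is the variance. It does not increase, and neither does $\|\theta(t)\|_\infty$. The \emph{dissipation time} is
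\[
t_\kappa=\inf\bigl\{t:\ \|\theta(t)\|\le\tfrac12\|\theta_0\|\ \text{ for every initial condition }\theta_0\text{ of mean zero}\bigr\}.
\]
We take $\kappa$ small and put $\ell=\kappa^{1/3}$. Constants $c,C$, and those hidden in $\lesssim$, are positive and never depend on $\kappa$ or on time.

\subsection{Synopsis of the results}

The first result holds in any dimension. The protocol may be aperiodic, and it may be tailored to $\kappa$ and to the initial condition.

\begin{theorem}\label{thm:limit}
Suppose that $\sup_t\|u(t)\|_{C^2}\le\Lambda$. Then $t_\kappa\ge c\,\kappa^{-1/3}$, with $c$ depending only on $\Omega$ and $\Lambda$. If $\theta_0$ is continuous on $\overline\Omega$ and does not vanish identically on the wall, there is $c'=c'(\Omega,\Lambda,\theta_0)>0$ such that
\begin{equation}\label{eq:lower}
\|\theta(t)\|^2\ge c'/t\qquad\text{for }1\le t\le c'\kappa^{-1/3}.
\end{equation}
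\end{theorem}

A blob of dye released in the interior meets the condition on $\theta_0$, once the mean is subtracted. Theorem~\ref{thm:limit} is the elementary half of the problem. Our main result is that both of its exponents are attained.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be simply connected. There is a $C^\infty$ divergence-free velocity field $u$, of period one in time, vanishing on $\partial\Omega$ and independent of $\kappa$, with the following properties.
\begin{enumerate}
\item[(i)] For every $\theta_0\in L^2$ and $t\ge0$,
\[
\|\theta(t)\|\le C\exp(-c\,\kappa^{1/3}t)\,\|\theta_0\| .
\]
Hence $c\,\kappa^{-1/3}\le t_\kappa\le C\kappa^{-1/3}$.
\item[(ii)] For every $\varepsilon>0$, every bounded $\theta_0$ and every $t\ge1$,
\[
\|\theta(t)\|^2\le C_\varepsilon\,t^{-1}(\kappa^{1/3}t)^{-\varepsilon}\,\|\theta_0\|_\infty^2 .
\]
\item[(iii)] There are three points of $\Omega$ such that, for every compact $K\subset\Omega$ avoiding them, every $\varepsilon>0$ and every integer $n\ge1$,
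\[
\frac1n\sum_{j=n+1}^{2n}\int_K\theta(j)^2\le C_{K,\varepsilon}\,\kappa^{-\varepsilon}\,n^{-2}\,\|\theta_0\|_\infty^2 .
\]
\end{enumerate}
\end{theorem}

By Eq.~\eqref{eq:lower} and (ii), the variance of a blob is $t^{-1+o(1)}$ as $\kappa\to0$ at the times $t=\kappa^{-\gamma}$, for every $0<\gamma<1/3$. Statement (iii) gives the $t^{-2}$ law for the central region as an upper bound, averaged in time and with a loss $\kappa^{-\varepsilon}$. The powers differ because the total variance includes the layer at the wall.

\section{No protocol outruns the wall}\label{sec:limit}

A layer of thickness $\rho$ at the wall exchanges fluid with its surroundings at a rate of order $\rho$ by advection, and at a rate $\kappa/\rho^2$ by diffusion. The sum is least when $\rho$ is of order $\ell$. This familiar balance can be made into a proof.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $\delta$ be the distance to the wall, which is smooth in a collar. The tangential derivatives of $u$ vanish on the wall. Incompressibility then makes the normal derivative of its normal component vanish there too. Thus
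\[
|u|\lesssim\delta,\qquad |u\cdot\nabla\delta|\lesssim\delta^2 .
\]
Take a smooth function $\alpha$ on the wall and extend it to be constant along normals. Take a smooth $\chi\ge0$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For small $\rho$ the function $\zeta=\alpha\,\chi(\delta/\rho)$ has zero normal derivative at the wall, so
\begin{equation}\label{eq:test}
\frac{d}{dt}\ip{\theta}{\zeta}=\ip{\theta}{u\cdot\nabla\zeta+\kappa\Delta\zeta},
\qquad
|u\cdot\nabla\zeta+\kappa\Delta\zeta|\lesssim(\rho+\kappa\rho^{-2})\one_{\delta<\rho}.
\end{equation}

First choose $\alpha=1$ and $\rho=\ell$, and let $\theta_0$ be $\zeta$ minus its mean. Then $\|\theta_0\|^2\ge c\ell$ and $\ip\theta\zeta=\ip\theta{\theta_0}$. By Eq.~\eqref{eq:test} this quantity changes at a rate at most $C\ell^{3/2}\|\theta_0\|\le C\ell\|\theta_0\|^2$. Therefore $\|\theta(t)\|\ge(1-C\ell t)\|\theta_0\|$, which is the bound on $t_\kappa$.

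Next let $\theta_0$ be as in the second assertion, and choose $\alpha$ with $\int_{\partial\Omega}\alpha\theta_0>0$. Then $\ip{\theta_0}\zeta\ge c_0\rho$ for all small $\rho$. Given $1\le t\le\eta\kappa^{-1/3}$, put $\rho=\eta/t$, so that $(\rho+\kappa\rho^{-2})t\le2\eta$. The maximum principle and Eq.~\eqref{eq:test} give
\[
\ip{\theta(t)}\zeta\ge(c_0-C\eta\|\theta_0\|_\infty)\rho\ge\tfrac12c_0\rho
\]
for a small fixed $\eta$. Since $\|\zeta\|^2\lesssim\rho$, we obtain $\|\theta(t)\|^2\gtrsim\rho$.
\end{proof}

A circular wall that rotates at bounded speed is at rest in a rotating frame, where the Laplacian is unchanged. The theorem therefore covers it too. Rotation can restore fast mixing in a central region \citep{Thiffeault2011}, but not in the whole container.

\section{A flow that is chaotic up to the wall}\label{sec:flow}

To reach the limit, a flow must mix the bulk and must also drain the wall layer as fast as the no-slip condition allows. We use the device of \citet{Katok1979}: slow down a cat map near four fixed points, fold the torus into a sphere, and open one of the points into a boundary. Related smooth models of pseudo-Anosov maps were built by \citet{Gerber1982}. Katok's smooth map of the disc is infinitely flat at the boundary, which is far too slow for our purpose. We shall use two particular powers that give a smooth map with no such flatness.

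\subsection{Slowing down the cat map}

The matrix
\[
A=\begin{pmatrix}1&2\\2&5\end{pmatrix},\qquad\text{with eigenvalues } e^{\pm\lambda}=3\pm2\sqrt2,
\]
acts on $\R^2/\Z^2$ and fixes the four points of $\frac12\Z^2/\Z^2$. Around each of them take orthonormal coordinates $x=(x_1,x_2)$ along the expanding and contracting directions, with polar coordinates $(r,a)$.

Fix a small $r_0$. Choose a smooth function $\omega(r)$, positive for $r>0$, that is proportional to $r$ near $0$, equals $1$ for $r\ge r_0$, and satisfies
\[
0\le k:=r\omega'/\omega\le1 .
\]
Put $d=\omega^q$, with $q=1$ at one of the four points and $q=2/3$ at the other three. Away from them set $d=\omega=1$ and $k=0$. In the discs $r<2e^\lambda r_0$ let $F$ be the time-one map of
\begin{equation}\label{eq:slow}
\dot x=V(x)=\lambda\,d\,Jx,\qquad J=\operatorname{diag}(1,-1),
\end{equation}
and elsewhere let $F=A$. The definitions agree for $r\ge e^\lambda r_0$, since such trajectories do not enter $r<r_0$ in unit time. The map $F$ preserves the measure $\mu$ of density $1/d$. Outside the discs we have $d=\omega=1$ at both $x$ and $Ax$. The derivative of $F$ is then that of the time-one map of Eq.~\eqref{eq:slow} with $d\equiv1$, and the local computations below cover this case as well.

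\subsection{Folding the torus into a container}

Remove the four points and identify $x$ with $-x$. The result is a sphere $M$ with four punctures, to which $F$, $\mu$ and $d$ descend. We call small neighborhoods of the punctures the \emph{ends}. On each end $d$ and $\varphi=2a$ are coordinates, and Eq.~\eqref{eq:slow} becomes
\begin{equation}\label{eq:end}
\dot d=q\lambda d^2\cos\varphi,\qquad \dot\varphi=-2\lambda d\sin\varphi .
\end{equation}
The density of $\mu$ in these coordinates is a constant times $d^{2/q-2}$.

For $q=1$ this density is constant. We attach the circle $d=0$ as a wall. The field \eqref{eq:end} has the stream function $\lambda d^2\sin\varphi$, so it is smooth up to the wall and vanishes there. It has one point of separation and one of reattachment, like the figure-eight experiment of \citet{Gouillart2008}.

For $q=2/3$ the density is proportional to $d$. We fill in the puncture, using the Cartesian coordinates $y=(d\cos\varphi,d\sin\varphi)$. Then $\mu$ is a multiple of area, and the stream function is the polynomial $\frac23\lambda\,y_2(y_1^2+y_2^2)$.

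Thus $F$ is a smooth diffeomorphism of a closed disc and preserves a smooth area form. By the theorem of \citet{Dacorogna1990} on prescribing a Jacobian, we may identify this disc with $\overline\Omega$ so that $\mu$ becomes a multiple of area. From now on $M$ is $\Omega$ with three points removed. The function $d$ is comparable to the distance from the wall and these three points.

It remains to produce a velocity field. Cut off the stream function $\lambda d^2\sin\varphi$ away from the wall, and let $F_1$ be the time-one map of the resulting steady flow. Then $F\circ F_1^{-1}$ preserves area and is the identity near the wall. The group of compactly supported area-preserving diffeomorphisms of the open disc is connected by smooth paths; this is the standard consequence of the theorem of \citet{Smale1959} and Moser's deformation argument. We run the steady flow during the first half period, and such a path from the identity to $F\circ F_1^{-1}$ during the second, each with a smooth start and stop. This defines the field $u$ of Theorem~\ref{thm:main}. Its period map is $F$.

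Fix $d_0$ so small that $\{d\le16d_0\}$ lies in the ends, and that $d$ changes by at most a factor of two along any trajectory of Eq.~\eqref{eq:end} that starts there and lasts at most unit time, forward or backward. We call $B=\{d\ge d_0/4\}$ the \emph{bulk}.

\subsection{Stretching of material lines and of gradients}

The slowing down reduces the rate of stretching to order $d$, but nowhere reverses it. We express this through increasing quadratic forms, in the manner of \citet{Wojtkowski1985}. With $\hat x=x/r$,
\begin{equation}\label{eq:DV}
DV=\lambda d\,J\,(I+qk\,\hat x\hat x^{T}).
\end{equation}

\begin{lemma}\label{lem:wm}
The map $F$ is weakly mixing with respect to area.
\end{lemma}

\begin{proof}
We use the following case of the criterion of \citet{KatokBurns1994}. Let $F$ be a smooth area-preserving diffeomorphism of a closed surface, and let $O$ and $O_F=\bigcup_{n\in\Z}F^n(O)$ be connected open sets. Suppose that a bounded continuous field $\mathcal Q$ of quadratic forms of signature $(1,1)$ on $O$ satisfies
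\[
\mathcal Q(DF^n\eta)-\mathcal Q(\eta)\ge c\,(|\eta|^2+|DF^n\eta|^2)
\]
whenever $n\ge1$ and both base points lie in $O$. Then $F$ is Bernoulli on $O_F$.

Our $F$ extends to a large torus, by extending the stream function of $u$. Take $O$ to be the interior of $B$, and $\mathcal Q(\eta)=\eta_1^2-\eta_2^2$, which is defined on all of $M$. By Eq.~\eqref{eq:DV},
\[
\dot{\mathcal Q}=2\lambda d\,\bigl(|\eta|^2+qk(\hat x\cdot\eta)^2\bigr).
\]
So $\mathcal Q$ increases at every step, and the first and last steps give the required inequality. Every orbit in an end leaves it in forward or backward time, so $O_F=M$. A Bernoulli map is weakly mixing.
\end{proof}

For scalar gradients we need an estimate that is uniform up to the wall. Give $M$ the metric $\omega^{-2}(dx_1^2+dx_2^2)$. In this metric each end is a half-infinite cylinder with coordinates $(\log d,\varphi)$, and a covector $\xi$ has length $|\xi|_*=\omega|\xi|$. Let $\widetilde F(x,\xi)=(Fx,DF^{-T}\xi)$ be the action of $F$ on covectors.

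\begin{lemma}\label{lem:escape}
For each $0<s<1$ there is a smooth real function $g(x,\xi)$, $\xi\ne0$, even and homogeneous of degree $s$ in $\xi$, and invariant under translation along the ends, such that
\begin{equation}\label{eq:escape}
g\circ\widetilde F-g\ge c\,d\,|\xi|_*^s .
\end{equation}
\end{lemma}

\begin{proof}
Put $P=\omega^2|\xi|^2$ and $Q=\omega^2(\xi_2^2-\xi_1^2)$. From $\dot\xi=-(DV)^T\xi$ and $\dot\omega/\omega=\lambda dk\cos2a$ we find
\begin{align*}
\frac{\dot Q}{2\lambda d\omega^2}
&=|\xi|^2+qk(\xi_1\cos a-\xi_2\sin a)^2+k(\xi_2^2-\xi_1^2)\cos2a\\
&=\Bigl(1+\frac{qk}2\Bigr)|\xi|^2
+k\Bigl[\Bigl(1-\frac q2\Bigr)(\xi_2^2-\xi_1^2)\cos2a-\frac q2\,(2\xi_1\xi_2)\sin2a\Bigr].
\end{align*}
The vector $(\xi_2^2-\xi_1^2,2\xi_1\xi_2)$ has length $|\xi|^2$, and $q\le1$. The right side is therefore at least $(1-k+qk)|\xi|^2\ge q|\xi|^2$. Hence $\dot Q\ge\lambda dP$. Also $|\dot P|\lesssim dP$, so $|\dot P|\le C_0\dot Q$.

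Let $Z=Q^2+\varepsilon_0^2P^2$ with $\varepsilon_0^2=s/(2C_0^2)$, and let $g=QZ^{s/4-1/2}$. Then
\[
\dot g=Z^{s/4-3/2}\Bigl[\dot Q\Bigl(\frac s2Q^2+\varepsilon_0^2P^2\Bigr)-\Bigl(1-\frac s2\Bigr)\varepsilon_0^2QP\dot P\Bigr].
\]
Since $C_0\varepsilon_0^2|Q|P\le\frac s4Q^2+\frac12\varepsilon_0^2P^2$, the bracket is at least $\dot Q(\frac s4Q^2+\frac12\varepsilon_0^2P^2)$. Thus $\dot g\ge c\,dP^{s/2}$. Both $d$ and $P$ change by bounded factors in unit time, and integration gives Eq.~\eqref{eq:escape}. On an end, $P$ and $Q$ are invariant under dilation of $x$, which is translation along the cylinder.
\end{proof}

\section{The scalar near the wall}\label{sec:wall}

\subsection{One period at a time}

Until Section~\ref{sec:decay} we normalize $\|\theta_0\|=1$. Write $f_n=\theta(n)$ and $D_n=\|\nabla f_n\|$ for $n\ge1$; all sums over $n$ have this range. Without diffusion one period would act by the unitary operator $Uf=f\circ F^{-1}$. We put
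\[
e_n=f_{n+1}-Uf_n,\qquad \sigma_n=f_{n+1}+Uf_n .
\]

\begin{lemma}\label{lem:step}
We have $\kappa\sum D_n^2\lesssim1$ and $\|\nabla\sigma_n\|\lesssim D_n$. Moreover,
\begin{equation}\label{eq:residual}
|\ip{e_n}{\phi}|\lesssim\kappa D_n\|\nabla\phi\|\quad\text{for }\phi\in H^1(\Omega),
\qquad \|e_n\|^2\lesssim\kappa D_n^2 .
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives $2\kappa\int_0^\infty\|\nabla\theta\|^2\,dt\le1$ and $\frac d{dt}\|\nabla\theta\|^2\le2\|\nabla u\|_\infty\|\nabla\theta\|^2$. Hence $D_n^2\lesssim\int_{n-1}^n\|\nabla\theta\|^2\,dt$, and $\|\nabla\theta(t)\|\lesssim D_n$ on $[n,n+1]$. This proves the first two claims.

Let $\phi_t$ be carried by $u$ without diffusion, with $\phi_{n+1}=\phi$. Then $\frac d{dt}\ip\theta{\phi_t}=-\kappa\ip{\nabla\theta}{\nabla\phi_t}$. Integrating over $[n,n+1]$ gives the first bound in Eq.~\eqref{eq:residual}. The choice $\phi=e_n$ gives the second.
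\end{proof}

For fixed $\kappa$ the sequence $f_n$ is square summable in $H^1$, so all the sums below are finite. For a symmetric operator $G$ that is bounded from $H^1$ to $L^2$, telescoping gives
\begin{equation}\label{eq:mult}
\sum_n\ip{(U^*GU-G)f_n}{f_n}=-\ip{Gf_1}{f_1}-\sum_n\ip{e_n}{G\sigma_n}.
\end{equation}
We shall use this identity twice, to compare the quantities
\[
X_\beta=\sum_n\int_\Omega d^{1-\beta}f_n^2,\qquad Y_\tau=\sum_n\|f_n\|_{H^\tau(B)}^2 .
\]
The first measures how long variance survives, with a discount near the wall. The second measures fine structure in the bulk.

\subsection{Draining the wall layer}

Fluid reaches the wall layer along a narrow band around the incoming separatrix. Much variance can collect near the wall only if the scalar in the bulk is concentrated on that band, and such concentration shows up in $Y_\tau$. The argument treats the three interior stagnation points in the same way.

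\begin{proposition}\label{prop:wall}
For $0<\beta\le1$ we have $X_\beta\lesssim\kappa^{-\beta/3}+Y_{\beta/3}$.
\end{proposition}

\begin{proof}
Put $b=\beta/3$. On each end let $E=d^3\cos^2(\varphi/2)$, which vanishes on the incoming separatrix $\varphi=\pi$. By Eq.~\eqref{eq:end},
\[
\dot E=\lambda dE\,[\,2+(3q-2)\cos\varphi\,],\qquad\text{so}\qquad \lambda dE\le\dot E\le3\lambda dE .
\]
Define
\[
G=(E+\kappa)^{-b}-\tfrac1{24}(d^3+\kappa)^{-b},\qquad
w_1=\frac{dE}{(E+\kappa)^{1+b}},\qquad
w_2=\frac{d^4}{(d^3+\kappa)^{1+b}},
\]
and $w=w_1+w_2$. Then $0<G\le(E+\kappa)^{-b}\le\kappa^{-b}$, and
\[
\dot G\le b\lambda\bigl(-w_1+\tfrac18qw_2\cos\varphi\bigr).
\]
Where $\cos\varphi\ge-\frac12$ we have $E\ge d^3/4$, and so $w_1\ge w_2/4$. Elsewhere both terms are nonpositive and the second is at most $-cw_2$. In either case $\dot G\le-cw$.

On every end the Euclidean gradient satisfies $|\nabla f|\lesssim|\partial_df|+d^{-1}|\partial_\varphi f|$. Hence $|\nabla E|^2\lesssim dE$ and $|\nabla d^3|^2\lesssim d^4$, which give
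\[
|\nabla G|^2\lesssim\kappa^{-1-b}w .
\]
The functions $E$ and $d$, and therefore $w$, change by bounded factors in unit time.

Now let $\overline G=\chi G$, where $\chi(d)\ge0$ is smooth, equals $1$ for $d\le d_0$, and vanishes for $d\ge2d_0$. Put
\[
\varpi=\one_B+\one_{d_0/4\le d\le8d_0}\,|\cos(\varphi/2)|^{-2b},\qquad
\overline w=w\one_{d\le d_0}+\varpi .
\]
On the annuli $d_0/4\le d\le8d_0$, each of $G$, $G\circ F$ and $w$ is at most $C\varpi$. Writing $\overline G\circ F-\overline G=\chi\,(G\circ F-G)+(\chi\circ F-\chi)\,G\circ F$, we obtain
\begin{equation}\label{eq:Gbar}
\overline G\circ F-\overline G\le-c\overline w+C\varpi,\qquad
|\nabla\overline G|^2+|\nabla\overline G|^2\circ F\lesssim\kappa^{-1-b}\overline w .
\end{equation}
Since $b<\frac12$, the fractional Hardy inequality for the distance to a smooth curve gives $\int\varpi f^2\lesssim\|f\|^2_{H^b(B)}$.

We apply Eq.~\eqref{eq:mult} to multiplication by $\overline G$. By Eqs.~\eqref{eq:residual} and \eqref{eq:Gbar}, for every $\eta>0$,
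\[
|\ip{e_n}{\overline G\sigma_n}|
\lesssim\kappa D_n\bigl(\kappa^{-b}D_n+\|\sigma_n\nabla\overline G\|\bigr)
\le C_\eta\kappa^{1-b}D_n^2+\eta\int\overline w\,(f_n^2+f_{n+1}^2).
\]
For small $\eta$ the last term is absorbed, and Lemma~\ref{lem:step} gives
\[
\sum_n\int\overline wf_n^2\lesssim\kappa^{-b}+Y_b .
\]

For $d\ge\ell$ we have $\overline w\gtrsim d^{1-\beta}$, because of the term $w_2$. For the rest we use the Poincar\'e inequality, along normals at the wall and in discs at the three points:
\[
\int_{d<\ell}d^{1-\beta}f^2
\lesssim\ell^{1-\beta}\Bigl(\int_{\ell<d<2\ell}f^2+\ell^2\|\nabla f\|^2\Bigr)
\lesssim\int\overline wf^2+\kappa^{1-b}\|\nabla f\|^2 .
\]
Summing over $n$ completes the proof.
\end{proof}

\section{The scalar in the bulk}\label{sec:bulk}

We must now prove what the strip model assumes: that the bulk disposes of whatever the wall sends into it. At small scales this follows from the stretching in Lemma~\ref{lem:escape}. At large scales it follows from weak mixing.

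\subsection{Operators on the punctured container}

We turn the function $g$ into an operator, as is done with escape functions for Anosov maps \citep{Faure2008}. The cylindrical metric lets us do so uniformly up to the wall.

Call a function or vector field on $M$ \emph{uniform} if it is bounded in that metric together with all its derivatives. A diffeomorphism is uniform if all its derivatives, and those of its inverse, are bounded. The map $F$ is uniform, because on the ends $V=d\,V_0$, with $V_0$ invariant under translation. A \emph{weight} is a positive function whose logarithm has a uniform gradient. Powers of $d$ are weights. So is $d+\ell$, with bounds independent of $\ell$, and so is the density $m$ of area with respect to the cylindrical volume. We write $\|f\|_t$ for the cylindrical $H^t$ norm of $m^{1/2}f$. Then $\|f\|_0=\|f\|$. The Poincar\'e inequality gives $\|f\|_1\lesssim\|\nabla f\|$ for functions of mean zero, where $\nabla$ is always the Euclidean gradient in $\Omega$.

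Let $\Psi^t$ be the class of uniform pseudodifferential operators of order $t$. Their kernels are supported within a bounded distance of the diagonal. Their $S^t_{1,0}$ symbol estimates, and the estimates for their smoothing parts, hold uniformly in a finite set of charts and the translates of these charts along the ends. We use the following standard facts, which reduce to the Euclidean ones by a uniform partition of unity \citep{Kordyukov1991,Shubin1992}.
\begin{enumerate}
\item[(P1)] An operator in $\Psi^t$ is bounded from $\|\cdot\|_{t'+t}$ to $\|\cdot\|_{t'}$. Products and adjoints obey the usual rules for principal symbols. A commutator of $\Psi^t$ with $\Psi^{t'}$ lies in $\Psi^{t+t'-1}$, and its symbol is given by the Poisson bracket.
\item[(P2)] Conjugation by a weight preserves $\Psi^t$ and the principal symbol. Conjugation by a uniform diffeomorphism preserves $\Psi^t$ and transports the principal symbol by the action on covectors.
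\item[(P3)] If $T\in\Psi^s$ is symmetric, $0<s<1$, and its principal symbol is at least $c|\xi|_*^s$, then $\ip{Tf}f\ge c'\|f\|_{s/2}^2-C\|f\|^2$. This is G\aa rding's inequality.
\end{enumerate}
The constants are uniform over bounded families of symbols and weights.

Fix a linear quantization that takes real even symbols to real symmetric operators. Let $G\in\Psi^s$ now denote the quantization of $g$, cut off near $\xi=0$. It does not depend on $\kappa$.

\begin{lemma}\label{lem:gain}
We have $\ip{(U^*GU-G)f}f\ge c\|d^{1/2}f\|_{s/2}^2-C\|d^{1/2}f\|^2$.
\end{lemma}

\begin{proof}
By Eq.~\eqref{eq:escape} and (P3), it is enough to show that $U^*GU-G=d^{1/2}Td^{1/2}$, where $T\in\Psi^s$ has principal symbol $(g\circ\widetilde F-g)/d$. The point to check is that the lower-order terms also carry the factor $d$.

Write $G=G_0+G_1$, with $G_1=\chi G\chi$. Here $\chi$ is supported deep in the ends and equals $1$ still deeper. The kernel of $G_0$ has compact support, so for $G_0$ the factor $d$ is immaterial and (P2) suffices. On the ends $U$ is the time-one member of the transport group $U_t$ of $V$. Therefore
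\[
U^*G_1U-G_1=\int_0^1U_t^*[V,G_1]U_t\,dt,\qquad [V,G_1]=d\,[V_0,G_1]+[d,G_1]V_0 .
\]
By (P1) and (P2), $[V,G_1]$ lies in $d\Psi^s$. Modulo $d$ times a symbol of order $s-1$, its symbol is the derivative of $\chi^2g$ along the flow on covectors. The flow of $V$ is uniform for $0\le t\le1$, and it changes $d$ by a uniform factor. Integration in $t$, followed by conjugation with $d^{1/2}$, gives the claim.
\end{proof}

\subsection{Small scales}

\begin{proposition}\label{prop:bulk}
For $0<s<1$ we have $Y_{s/2}\lesssim\kappa^{-s/2}+X_s$.
\end{proposition}

\begin{proof}
We switch $G$ off inside the diffusive layer by using
\[
G_\ell=vGv,\qquad v=\frac d{d+\ell},
\]
in Eq.~\eqref{eq:mult}. The errors will be measured by
\[
R(f)^2=\ell^{1-s}\|vf\|^2+\ell^{3-s}\|\nabla f\|^2 .
\]
Since $\ell^{1-s}v^2\le d^{1-s}$, Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:Rsum}
\sum_n\bigl(R(f_n)^2+R(\sigma_n)^2\bigr)\lesssim X_s+\kappa^{-s/3}.
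\end{equation}
For $f$ of mean zero, interpolation between $\|\cdot\|_0$ and $\|\cdot\|_1$ gives
\begin{equation}\label{eq:interp}
\|vf\|_s\lesssim\ell^{-s}\|vf\|+\ell^{1-s}\|\nabla f\|\lesssim\ell^{-(1+s)/2}R(f).
\end{equation}

\emph{The gain from stretching.} Let $v'=v\circ F$. The ratio $v'/v$ is uniform. Since $|d\circ F-d|\lesssim d^2$, we also have $|v'-v|\lesssim\ell v$. Now
\[
\ip{(U^*G_\ell U-G_\ell)f}f=\ip{(U^*GU-G)vf}{vf}+\ip{(v'-v)f}{U^*GU(v'+v)f}.
\]
The last term is at most $C\ell\|vf\|\,\|vf\|_s\lesssim R(f)^2$ in absolute value. On $B$ the function $d^{1/2}v$ is smooth and bounded below, uniformly in $\ell$. So Lemma~\ref{lem:gain} gives
\begin{equation}\label{eq:gain}
\ip{(U^*G_\ell U-G_\ell)f}f\ge c\|f\|_{H^{s/2}(B)}^2-C\int d^{1-s}f^2-CR(f)^2 .
\end{equation}

\emph{The cost of diffusion.} Split $G=G^{\rm lo}+G^{\rm hi}$ by a smooth cutoff of its symbol at the Batchelor wavenumber $|\xi|_*=\kappa^{-1/2}$. The families $G^{\rm lo}$, $\kappa^{s/2}G^{\rm lo}$ and $\kappa^{(s-1)/2}G^{\rm hi}$ are bounded in $\Psi^s$, $\Psi^0$ and $\Psi^1$, respectively. The second bound in Eq.~\eqref{eq:residual} gives
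\begin{equation}\label{eq:hi}
|\ip{e_n}{vG^{\rm hi}v\sigma_n}|\lesssim\kappa^{1/2}D_n\cdot\kappa^{(1-s)/2}D_n=\kappa^{1-s/2}D_n^2 .
\end{equation}

For the low part we need the Euclidean gradient. There are finitely many uniform vector fields $L_i$, and weights $v_i$ equal to $1$ or $1/d$, such that $|\nabla f|$ is comparable to $\sum_iv_i|L_if|$. On the ends the fields are $d\,\partial_d$ and $\partial_\varphi$. Their weight is $1/d$, except for $\partial_\varphi$ at the wall, whose weight is $1$. We have
\[
v_iL_i(vG^{\rm lo}vf)=v_ivG^{\rm lo}vL_if+v_ivT_ivf,
\]
where
\[
T_i=(L_i\log v)G^{\rm lo}+[L_i,G^{\rm lo}]+G^{\rm lo}(L_i\log v)
\]
is bounded in $\Psi^s$. We estimate the first term with (P2), and the second with $v_iv\le1/\ell$. The result is
\[
\|\nabla(vG^{\rm lo}vf)\|\lesssim\kappa^{-s/2}\|\nabla f\|+\ell^{-1}\|vf\|_s .
\]
In particular $vG^{\rm lo}vf\in H^1(\Omega)$, since isolated points are removable for $H^1$. The first bound in Eq.~\eqref{eq:residual}, together with Eq.~\eqref{eq:interp}, now yields
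\begin{equation}\label{eq:lo}
|\ip{e_n}{vG^{\rm lo}v\sigma_n}|
\lesssim\kappa^{1-s/2}D_n^2+\ell^2D_n\|v\sigma_n\|_s
\lesssim\kappa^{1-s/2}D_n^2+R(f_n)R(\sigma_n).
\end{equation}

Finally, $|\ip{G_\ell f_1}{f_1}|\lesssim\|vf_1\|_{s/2}^2\lesssim D_1^s\lesssim\kappa^{-s/2}$. Insert this and Eqs.~\eqref{eq:gain}--\eqref{eq:lo} into Eq.~\eqref{eq:mult}. The sums are bounded by Eq.~\eqref{eq:Rsum} and Lemma~\ref{lem:step}.
\end{proof}

\subsection{Large scales}

A weakly mixing map cannot keep a scalar correlated with one fixed pattern for much of the time. This is the averaging idea used by \citet{Constantin2008}. We need a version that sees the wall layer only through the weight $d^{1-s}$.

\begin{proposition}\label{prop:large}
Let $0<s<1$ and let $\phi$ be bounded. For every $\eta>0$,
\[
\sum_n\ip{f_n}\phi^2\le\eta X_s+C_{\eta,\phi}.
\]
\end{proposition}

\begin{proof}
We may subtract the mean of $\phi$. Put $\phi_j=\phi\circ F^j$, $W=d^{1-s}$ and $W_N=N^{-1}\sum_{j=0}^{N-1}W\circ F^j$. Note that $1/W$ is integrable. The norm of a Gram matrix is at most its Hilbert--Schmidt norm. Applied to the functions $\phi_jW_N^{-1/2}$, this gives
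\begin{equation}\label{eq:gram}
\frac1N\sum_{j<N}\ip{U^jf}\phi^2\le\eta_N\int W_Nf^2=\frac{\eta_N}N\sum_{j<N}\int W\,(U^jf)^2,
\end{equation}
where
\[
\eta_N^2=\frac1{N^2}\sum_{i,j<N}\Bigl(\int\frac{\phi_i\phi_j}{W_N}\Bigr)^2 .
\]
By Lemma~\ref{lem:wm} and the ergodic theorem, $W_N$ tends almost everywhere to a positive constant $\overline W$. By convexity, $1/W_N$ is dominated by the time averages of $1/W$, which converge in $L^1$. Hence $1/W_N\to1/\overline W$ in $L^1$. Weak mixing gives $N^{-2}\sum_{i,j<N}\ip{\phi_i}{\phi_j}^2\to0$. As the $\phi_j$ are uniformly bounded, $\eta_N\to0$.

Lemma~\ref{lem:step} implies $\sum_n\|f_{n+j}-U^jf_n\|^2\le j^2\sum_n\|e_n\|^2\lesssim j^2$. We apply Eq.~\eqref{eq:gram} to $f=f_n$, sum over $n$, and replace $U^jf_n$ by $f_{n+j}$ on both sides. The first $N$ terms of the series are bounded by $\|\phi\|^2$ each, so
\[
\sum_n\ip{f_n}\phi^2\le4\eta_NX_s+C_{N,\phi}.
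\]
It remains to choose $N$ large.
\end{proof}

\section{Rates of mixing}\label{sec:rates}

\subsection{Joining the wall to the bulk}

The wall estimate asks for $s/3$ derivatives in the bulk, and the bulk estimate supplies $s/2$. This margin allows us to close the argument.

\begin{proposition}\label{prop:key}
For every $0<\beta\le1$ and every $\theta_0$ of mean zero,
\begin{equation}\label{eq:key}
\sum_{n\ge1}\int_\Omega d^{1-\beta}\,\theta(n)^2\le C_\beta\,\kappa^{-\beta/3}\|\theta_0\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Put $s=2\beta/3$. The embedding of $H^{s/2}(B)$ in $H^{s/3}(B)$ is compact. For every $\eta>0$ there are therefore finitely many bounded functions $\phi^{(i)}$ such that
\[
\|f\|_{H^{s/3}(B)}^2\le\eta\|f\|_{H^{s/2}(B)}^2+\sum_i\ip f{\phi^{(i)}}^2 .
\]
Use Proposition~\ref{prop:wall} with $s$ in place of $\beta$, then this inequality, and then Propositions~\ref{prop:bulk} and~\ref{prop:large}. For all $\eta,\eta'>0$ we obtain
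\[
X_s\le C\kappa^{-s/3}+C\eta\,(\kappa^{-s/2}+X_s)+\eta'X_s+C_{\eta,\eta'},
\]
where $C$ does not depend on $\eta$ or $\eta'$. Choose both small. Since $X_s$ is finite, $X_s\lesssim\kappa^{-s/2}$.

Proposition~\ref{prop:bulk} now gives $Y_{s/2}\lesssim\kappa^{-s/2}$, that is, $Y_{\beta/3}\lesssim\kappa^{-\beta/3}$. A second use of Proposition~\ref{prop:wall}, this time with $\beta$ itself, proves Eq.~\eqref{eq:key}.
\end{proof}

\subsection{Exponential and algebraic decay}\label{sec:decay}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\mathcal V(t)=\|\theta(t)\|^2$. By periodicity, Eq.~\eqref{eq:key} may be restarted at any integer time.

(i) With $\beta=1$, Eq.~\eqref{eq:key} and the monotonicity of $\mathcal V$ give $n\mathcal V(n)\le C\kappa^{-1/3}\mathcal V(0)$. The norm is thus halved after $\lceil4C\kappa^{-1/3}\rceil$ periods. Iteration gives the exponential bound. The lower bound on $t_\kappa$ is Theorem~\ref{thm:limit}.

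(ii) Normalize $\|\theta_0\|_\infty=1$, and take $0<\beta<1$. Restart Eq.~\eqref{eq:key} at time $n$. For some integer $j\in(n,2n]$ we then have $\int d^{1-\beta}\theta(j)^2\le C\kappa^{-\beta/3}\mathcal V(n)/n$. The set $\{d<\rho\}$ has area at most $C\rho$, and $|\theta|\le1$. So for every $\rho>0$,
\[
\mathcal V(2n)\le\mathcal V(j)\le C\rho+C\rho^{\beta-1}\kappa^{-\beta/3}\mathcal V(n)/n .
\]
Optimizing in $\rho$ gives
\[
\mathcal V(2n)\le C_1\bigl(\kappa^{-\beta/3}\mathcal V(n)/n\bigr)^{1/(2-\beta)} .
\]
We claim that $\mathcal V(n)\le C_2(\kappa^{-\beta/3}/n)^{1/(1-\beta)}$ for $n=1,2,4,\dots$. This holds at $n=1$ if $C_2\ge|\Omega|$. It passes from $n$ to $2n$ if $C_1C_2^{1/(2-\beta)}2^{1/(1-\beta)}\le C_2$, which is true for large $C_2$. Monotonicity extends the bound to all $t\ge1$, with a larger constant. With $\varepsilon=\beta/(1-\beta)$ we have $(\kappa^{-\beta/3}/t)^{1/(1-\beta)}=t^{-1}(\kappa^{1/3}t)^{-\varepsilon}$.

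(iii) On $K$ the function $d$ is bounded below. Restarting Eq.~\eqref{eq:key} at time $n$ and using (ii), we find
\[
\sum_{j>n}\int_K\theta(j)^2\lesssim\kappa^{-\beta/3}\mathcal V(n)\lesssim\kappa^{-(\beta+\varepsilon')/3}\,n^{-1}\|\theta_0\|_\infty^2
\]
for any $\beta\in(0,1]$ and $\varepsilon'>0$. Choose both small and divide by $n$.
\end{proof}

\section{Perspectives}\label{sec:persp}

\subsection{What remains open?}

Our velocity field is prescribed kinematically. We have not shown that it can be driven by boundary motion alone in a Stokes flow, and we have proved no upper bound for the figure-eight protocol itself. The lower bound holds in three dimensions, but the construction that attains it is planar.

Theorem~\ref{thm:main}(i) shows that every strange eigenmode of our flow decays at a rate of at least $c\kappa^{1/3}$. Theorem~\ref{thm:limit} bounds the time needed to halve the norm, and does not by itself produce an eigenmode that decays this slowly. We expect such a mode to exist, but have not proved it. Nor do we know whether the factors involving $\varepsilon$ in (ii) and (iii) can be removed or replaced by logarithms.

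\subsection{Synthesis}

Without a wall, the best smooth stirring has a dissipation time of order $\log(1/\kappa)$. With a no-slip wall it has a dissipation time of order $\kappa^{-1/3}$, and in two dimensions a single periodic protocol achieves this for all small $\kappa$. The exponent is the one with which a steady shear erases variations along its streamlines \citep{Rhines1983}. What chaos contributes is that \emph{every} pattern in the container decays at least this fast. To do better one must give up a hypothesis of Theorem~\ref{thm:limit}. One might let the wall slip or stretch, or allow rougher velocity fields, for which much faster stirring is known to be compatible with no slip \citep{Yao2017}.

\end{document}
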